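# Scattering maps determine open hyperbolic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the scattering map of a compact Riemannian manifold of dimension at least three, with strictly convex boundary and hyperbolic trapped set, determines the geodesic flow up to smooth conjugacy. In particular it determines the lengths and the homotopy classes of the geodesics joining boundary points. This follows from a general theorem on open hyperbolic systems. As an application, every negatively curved locally symmetric manifold in this class is determined up to isometry by its scattering map.

&nbsp;

The *lens rigidity problem* asks whether a compact Riemannian manifold with boundary is determined by the entry vectors, exit vectors and lengths of the geodesics which cross it. Without trapping, two manifolds with the same data have conjugate geodesic flows, since one can follow each geodesic from its entry point. With trapping this construction misses the trapped set, and the data do not visibly record the homotopy class of a geodesic. Guillarmou [Gu, §1.4] singled out both difficulties. Because of them, Cekić–Guillarmou–Lefeuvre [CGL, Conjectures 1.6 and 1.7] state marked lens rigidity and lens rigidity as separate conjectures.

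We remove both difficulties when the trapped set is hyperbolic. Using the framework of Dyatlov–Guillarmou [DG] for open hyperbolic systems, we prove that:

- the scattering map and the travel times determine such a system up to smooth conjugacy (Theorem 1);
- for geodesic flows, the scattering map alone determines the travel times, the fundamental group and the marked boundary distance (Theorem 2);
- negatively curved locally symmetric manifolds are scattering rigid (Theorem 3).

We work under four assumptions. The first two are:

**(A1)** $\overline{\mathcal U}$ is a compact manifold with interior $\mathcal U$ and nonempty boundary, and $X$ is a $C^\infty$ vector field on it without zeros, with flow $\varphi^t$.

**(A2)** The boundary is strictly convex: if $\rho$ is a boundary defining function, then $X^2\rho<0$ at every boundary point where $X\rho=0$.

Split the boundary into $\partial_\mp\mathcal U=\{\pm X\rho>0\}$ and $\partial_0\mathcal U=\{X\rho=0\}$. Let $t_+(x),t_-(x)\in[0,\infty]$ be the times which the forward and backward trajectories of $x$ spend in $\overline{\mathcal U}$. When they are finite, the exit and entry points are $\beta_\pm(x)=\varphi^{\pm t_\pm(x)}(x)$. Put
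$$\Gamma_\pm=\{t_\mp=\infty\},\qquad K=\Gamma_+\cap\Gamma_-,$$
and call the points outside $\Gamma_+\cup\Gamma_-$ *nontrapped*.

**(A3)** $K$ is hyperbolic: $T_K\mathcal U=\mathbb RX\oplus E_s\oplus E_u$, where the splitting is continuous and invariant, and $E_s$, $E_u$ are uniformly exponentially contracted in positive and negative time respectively. The dimension $d$ of $E_u$ is constant.

**(A4)** For a smooth measure and some $C,\nu>0$, we have $\operatorname{vol}\{t_\pm>T\}\le Ce^{-\nu T}$.

The *scattering map* $S$ and the *travel time* $\ell$ are the restrictions of $\beta_+$ and $t_+$ to $\partial_-\mathcal U\setminus\Gamma_-$. Two systems with the same $d$ are *scattering equivalent* if their boundaries are identified by a diffeomorphism which preserves $\partial_\pm$, and under which $S_1,S_2$ have the same domain and coincide.

**Conjugacy of flows.** The basic result is the following.

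**Theorem 1.** *Let $(\overline{\mathcal U}_1,X_1)$ and $(\overline{\mathcal U}_2,X_2)$ satisfy (A1)–(A4) and be scattering equivalent, with $\ell_1=\ell_2$. Then there is a homeomorphism $\Psi:\overline{\mathcal U}_1\to\overline{\mathcal U}_2$, equal to the identity on the boundary, which is a $C^\infty$ diffeomorphism between the interiors and satisfies $\Psi_*X_1=X_2$.*

The two systems need not be close, and the manifolds are not assumed to be homeomorphic. It follows that the boundary data determine the periods of closed trajectories, the Ruelle zeta function and the Pollicott–Ruelle resonances of $X$.

**Geodesic flows.** Let $M$ be a compact connected Riemannian manifold with nonempty strictly convex boundary and hyperbolic trapped set. Conjugate points are allowed. The geodesic flow on $SM$ satisfies (A1)–(A3), and (A4) holds by [Gu, Proposition 2.4].

An isometry $\partial M_1\cong\partial M_2$ identifies $\partial SM_1$ with $\partial SM_2$ through the tangential and normal components of vectors. We write $x_{j,v}$ for the geodesic of $M_j$ with entry vector $v$.

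**Theorem 2.** *Let $M_1,M_2$ be two such manifolds of dimension $n\ge3$, with boundaries identified by an isometry, and assume that $S_1=S_2$. Then:*

1. *$\ell_1=\ell_2$, and so the geodesic flows are conjugate as in Theorem 1.*
2. *There is a continuous map $f:M_1\to M_2$, equal to the identity on the boundary and inducing an isomorphism of fundamental groups, such that $f\circ x_{1,v}$ is homotopic to $x_{2,v}$ with fixed endpoints for every nontrapped $v$. The lift of $f$ to the universal covers preserves the distances between boundary points.*

**Locally symmetric spaces.** Theorem 2 gives a global rigidity result.

**Theorem 3.** *In Theorem 2, assume that $M_1$ is locally symmetric and negatively curved. Then there is an isometry $M_1\to M_2$ equal to the identity on the boundary.*

**Motivation and discussion.** A manifold as above is *of Anosov type* if it also has no conjugate points. Conjecture 1.7 of [CGL] says that such manifolds are determined by $(S,\ell)$. Theorem 3 proves it for $n\geq3$ when one of the two manifolds is locally symmetric and negatively curved, and it does not use $\ell$.

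We do not prove that conjecture in variable curvature. Theorem 2 reduces it to the marked problem, which is the analogue of the Burns–Katok conjecture. Indeed, manifolds of Anosov type are aspherical, so $f$ is a homotopy equivalence preserving the marked lens data.

In the orientable three-dimensional case these manifolds are irreducible. By Waldhausen's theorem [He, Theorem 13.6], a homotopy equivalence between them which is a diffeomorphism on the boundary is homotopic, relative to the boundary, to a diffeomorphism. In that case $S$ therefore determines the diffeomorphism type, and Conjecture 1.6 of [CGL] implies Conjecture 1.7.

**Previous work and methods of the proofs.** For the relation between scattering data and conjugacy of Hamiltonian flows, see Eptaminitakis–Stefanov [ES]. In the presence of hyperbolic trapping, the closest results are:

- deformation lens rigidity in negative curvature, by Guillarmou [Gu];
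- local lens rigidity in nonpositive curvature [CGL], following the marked version of Lefeuvre [Le];
- scattering rigidity when both manifolds are real analytic, by Guedes Bonthonneau–Guillarmou–Jézéquel [BGJ];
- recovery of the metric outside the convex core, by Stefanov–Uhlmann–Vasy [SUV];
- marked rigidity for surfaces, by Guillarmou–Mazzucchelli [GM] and Erchenko–Lefeuvre [EL].

For special trapped geometries see Croke [Cr2], Croke–Herreros [CH] and Noakes–Stoyanov [NS].

In [DG], the transport equation near $K$ is treated as a scattering problem. If one measures enough derivatives along the unstable direction, hyperbolicity beats any fixed exponential growth and leaves a finite-dimensional remainder. Outgoing solutions are then singular only in the directions $E_+^*$, and a solution which is both outgoing and incoming is smooth.

Our real-variable estimate for the nonlinear equation $d\Psi(X_1)=X_2\circ\Psi$ resembles this principle. The finite-dimensional remainder is a Taylor polynomial on an unstable disc. Every such disc contains a point which leaves $\mathcal U$ in bounded time, and at that point the equality $S_1=S_2$ bounds all Taylor coefficients. The resolvent of [DG] itself is used in the last step, to synchronize the two flows, by an argument from [Gu].

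Approximation by Taylor polynomials under contractions is familiar from normal forms [GK] and from the work of Yomdin [Yo]. Matching unstable Jacobians is a standard device in smooth rigidity [dL]. Theorem 3 uses the barycenter method of Besson–Courtois–Gallot [BCG], which was applied to simply connected domains in [Cr1, BI].

**Structure of the paper.** Section 2 concerns a single open system. The main estimate is proved in Section 3, and Theorem 1 in Section 4. Section 5 contains the proofs of Theorems 2 and 3, and Section 6 gives examples.

## 2. Dynamical preliminaries

### 2.1. Basic properties

Embed $\overline{\mathcal U}$ in a closed Riemannian manifold $\mathcal M$, and extend $X$ so that a trajectory which leaves $\overline{\mathcal U}$ never returns [DG, Lemma 2.1]. By (A4), nontrapped points are dense. By [DG, Lemmas 2.2 and 2.4], $K\subset\mathcal U$ and
$$x\to K\iff \min(t_-(x),t_+(x))\to\infty. \tag{2.1}$$

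Strict convexity has the following standard consequences.

- The maps $t_\pm,\beta_\pm$ are continuous on $\overline{\mathcal U}\setminus\Gamma_\mp$, and smooth there away from $\partial_0\mathcal U$.
- Trajectories of length at least $1$ meet the boundary at an angle bounded below.
- The points with $\min(t_-,t_+)\ge1$ lie in a compact subset of $\mathcal U$.
- $\ell(v)\to\infty$ exactly when $v$ approaches the compact set $\Gamma_-\cap\partial\mathcal U\subset\partial_-\mathcal U$.

For $x\in\overline{\mathcal U}$, let $\Sigma_x$ be the image under $\exp_x$ of a small ball of fixed radius in $X(x)^\perp$. We use this ball as a chart. A *holonomy* is a map between two transversals obtained by following the flow near a given piece of trajectory. For $v\in\partial_-\mathcal U$, let $P^t_v$ be the holonomy from $\partial\mathcal U$ to $\Sigma_{\varphi^t(v)}$.

A family of germs of diffeomorphisms is *tame* if, for every $k$, the derivatives of order $1,\dots,k$ of the germs and of their inverses are uniformly bounded at the base points. Compositions of tame families are tame. So are holonomies over bounded times between uniformly transversal sections.

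By [DG, Lemma 2.10], the annihilators of $\mathbb RX\oplus E_u$ and $\mathbb RX\oplus E_s$ extend to continuous invariant subbundles $E_+^*$ over $\Gamma_+$ and $E_-^*$ over $\Gamma_-$. These annihilate $X$, and they intersect only in the zero section. For $v_0\in\Gamma_-\cap\partial\mathcal U$, the *stable space* at $v_0$ is the common kernel of $E_-^*(v_0)$ in $T_{v_0}\partial\mathcal U$. It has codimension $d$.

### 2.2. Unstable discs

Fix $v_0\in\Gamma_-\cap\partial\mathcal U$, a chart of $\partial\mathcal U$ near $v_0$, and a $d$-dimensional linear subspace $E$ transversal to the stable space at $v_0$. Define
$$J(v,t)=\big|\det\big(dP^t_v(v)|_E\big)\big|.$$
We write $a\asymp b$ when $a/b$ is bounded above and below by positive constants. The next lemma collects the standard properties of the graph transform.

**Lemma 2.1.** *There are a neighborhood $W$ of $v_0$, arbitrarily small closed balls $B\subset B'$ centered at $0\in\mathbb R^d$, constants $\Lambda>\gamma>0$, and embeddings*
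$$\kappa_{v,t}:B'\to v+E,\qquad \kappa_{v,t}(0)=v,\qquad v\in W,\quad 0\le t\le\ell(v),$$
*such that the following hold uniformly in $v$ and $0\le t'\le t$.*

1. *$P^t_v$ is defined near the image of $\kappa_{v,t}$, with travel times within $1/2$ of $t$. The embedding $\xi_{v,t}=P^t_v\circ\kappa_{v,t}$ has bounded derivatives of every order, and its differential is bounded below. If $t$ and $\ell(v)-t$ are large, its image is tangent to a fixed narrow cone field around $E_u$.*

2. *The map $G=\kappa_{v,t'}^{-1}\circ\kappa_{v,t}:B\to B'$ is defined, and for every $k$*
$$\|G\|_{C^k(B)}\le C_ke^{-\gamma(t-t')},\qquad \|(dG)^{-1}\|\le Ce^{\Lambda(t-t')},\qquad \|\kappa_{v,t}-v\|_{C^k(B)}\le C_ke^{-\gamma t}.$$

3. *$|\det d\kappa_{v,t}|\asymp J(v,t)^{-1}$ on $B$, and*
$$C^{-1}e^{\gamma(t-t')}\le J(v,t)/J(v,t')\le Ce^{\Lambda(t-t')}. \tag{2.2}$$

*Proof.* Near $K$, choose a narrow unstable cone field which is preserved and expanded by holonomies over a fixed large time $T_1$. Since $E$ is transversal to the stable space, $dP^T_vE$ lies inside this cone for some large $T$, first for $v=v_0$ and then for $v$ in a neighborhood $W$. By (2.1), the trajectory of $v$ stays near $K$ between the times $T$ and $\ell(v)-T$.

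On this interval, apply the graph transform to the image of $v+E$; see [KH, Theorem 6.2.8], and [Dy] for the $C^k$ bounds. At the times $T+iT_1$ we obtain graphs over balls of a fixed radius, tangent to the cones, with uniformly bounded derivatives of every order. Each graph is pulled back into the previous one by a map $g_i$ of the parameter balls. These maps fix $0$, satisfy $\|dg_i\|\le1/2$, and have bounded higher derivatives. For other $t$, transport the nearest graph by a holonomy over a bounded time. This defines $\xi_{v,t}$ and $\kappa_{v,t}$.

A composition of $m$ maps $g_i$ has $C^k$ norm at most $C_k2^{-m}$. Indeed, by the chain rule and induction on $k$, the bounds $a_m$ for its $k$-th derivatives satisfy $a_{m+1}\le a_m/2+C4^{-m}$. This gives the $C^k$ estimates in part 2. The bound on $(dG)^{-1}$ holds because the differential of the flow grows at most exponentially.

The variations over $B$ of the travel time and of $\log|\det d\kappa_{v,t}|$ are bounded by geometric series, with sums proportional to the radius of $B$. This gives the remaining statements. ∎

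By making the balls small, we ensure that the disc $\xi_{v,t}(B)$ lies in $\mathcal U$ when $1\le t\le\ell(v)-1$.

Fix finitely many pairs $(W,E)$ such that the sets $W$ cover $\Gamma_-\cap\partial\mathcal U$. By (2.1), every $x\notin\Gamma_+$ near $K$ has the form $\varphi^t(v)$ with $v$ in one of the sets $W$. We call $\xi_{v,t}(B)$ an *unstable disc* through $x$. It does not meet $\Gamma_+$.

Reversing time, we get a *stable disc* through every $y\notin\Gamma_-$ near $K$. On this disc $t_+\le t_+(y)+1$.

**Lemma 2.2.** *There are a neighborhood $V_0$ of $K$ and $C,\varepsilon>0$ with the following property. Let $x\in V_0\setminus\Gamma_+$ and $y\in V_0\setminus\Gamma_-$ be at distance $\varrho<\varepsilon$. Then $x$ is joined to $y$ by a path of length at most $C\varrho$ which runs first in the unstable disc through $x$, then along the flow, and then in the stable disc through $y$.*

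*Proof.* The unstable disc and the local flow-out of the stable disc have complementary dimensions, uniform size and uniform $C^2$ bounds. They are uniformly transversal by part 1 of Lemma 2.1. By the inverse function theorem they meet within distance $C\varrho$ of $x$ and $y$. ∎

**Lemma 2.3.** *There is $T_0$ such that for each $\eta>0$ there is $T$ with the following property. If $v\in W$ and $T_0\le t\le\ell(v)-1$, then some $z\in B$ satisfies*
$$|z|\le\eta,\qquad t_+(\xi_{v,t}(z))\le T.$$

*Proof.* By (2.1), choose $T_0$ so that $\{\min(t_-,t_+)\ge T_0\}$ lies in a compact subset $V_1$ of $V_0$. If $x=\varphi^t(v)$ has $t_+(x)\le T_0$, take $z=0$.

Otherwise $x\in V_1$. Since $\Gamma_-$ has empty interior, there is a finite set $Y\subset V_0\setminus\Gamma_-$, depending only on $\eta$, which comes as close as we like to every point of $V_1$. Apply Lemma 2.2 to $x$ and a nearby $y\in Y$. The point where the path leaves the unstable disc has $t_+\le\max_Yt_++2$. ∎

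### 2.3. Extension across the trapped set

Let $V$ be a neighborhood of $K$. The first lemma below is Whitney's argument [Wh].

**Lemma 2.4.** *If $u\in C^\infty(V\setminus K)$ has bounded derivatives of every order, then $u$ extends smoothly to $V$.*

*Proof.* Work in a chart near a point of $K$, and let $x,y$ be nearby nontrapped points. The first two pieces of the path in Lemma 2.2 avoid $\Gamma_+$, and the third avoids $\Gamma_-$. So the path avoids $K$. Integrating along it gives, for every multiindex $\alpha$,
$$|\partial^\alpha u(y)-\partial^\alpha u(x)-d\partial^\alpha u(x)\cdot(y-x)|\le C_\alpha|x-y|^2 .$$
Thus each $\partial^\alpha u$ is Lipschitz on the dense set of nontrapped points and extends continuously. The inequality persists for the extensions, so they are the derivatives of a smooth function. ∎

The second lemma is the Livšic argument of [Gu].

**Lemma 2.5.** *If $u\in C^\infty(V\setminus K)$ and $Xu$ extends smoothly to $V$, then so does $u$.*

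*Proof.* After multiplying by a cutoff equal to $1$ near $K$, we may assume that $u$ vanishes near $\partial\mathcal U$ and that $f=Xu\in C_0^\infty(\mathcal U)$. Consider
$$R_\pm(\lambda)f(x)=\int_0^{t_\mp(x)}e^{-\lambda t}f(\varphi^{\mp t}(x))\,dt .$$
By [DG, Theorem 1 and Lemma 4.5], applied to $\pm X$, the operators $R_\pm(\lambda):C_0^\infty(\mathcal U)\to\mathcal D'(\mathcal U)$ continue meromorphically to $\mathbb C$. Away from the poles, $\operatorname{WF}(R_\pm(\lambda)f)\subset E^*_\pm$.

By (A4), the integrals converge in $L^1$ for $\operatorname{Re}\lambda>-\nu$, so $0$ is not a pole. Almost everywhere we have $u=R_+(0)f=-R_-(0)f$. The wavefront set of this distribution lies in both $E_+^*$ and $E_-^*$, so it is empty. ∎

## 3. Estimates on holonomies

In this section the two systems are scattering equivalent. We do not assume that $\ell_1=\ell_2$.

### 3.1. Statement

The set $\Gamma_-\cap\partial\mathcal U$ is the same for both systems. Fix $v_0$ in it, and choose $E$ transversal to both stable spaces at $v_0$. Apply Lemma 2.1 to both systems with the same $W,B,B',\gamma,\Lambda$, and fix a smaller neighborhood $W'\Subset W$ of $v_0$. Since $S_1=S_2=S$, we have for nontrapped $v\in W$
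$$J_1(v,\ell_1(v))\asymp|\det(dS(v)|_E)|\asymp J_2(v,\ell_2(v)). \tag{3.1}$$
We use the Jacobians as clocks to compare the two flows.

**Proposition 3.1.** *For every $R>1$, the germs*
$$P^{t'}_{2,v}\circ(P^t_{1,v})^{-1}:\Sigma_{\varphi_1^t(v)}\to\Sigma_{\varphi_2^{t'}(v)}$$
*form a tame family as $v\in W'\setminus\Gamma_-$, $t\in[0,\ell_1(v)]$ and $t'\in[0,\ell_2(v)]$ vary subject to*
$$R^{-1}\le J_2(v,t')/J_1(v,t)\le R .$$

### 3.2. Two lemmas

The first lemma says what the scattering map gives at a point which escapes quickly. Put $\vartheta=\gamma/\Lambda$.

**Lemma 3.2.** *Let $v\in W$, $1\le t\le\ell_1(v)-1$ and $1\le t'\le\ell_2(v)-1$. Assume that $J_2(v,t')=\delta J_1(v,t)$ with $\delta\le1$, and that*
$$\kappa^1_{v,t}(B)\subset W\cap\kappa^2_{v,t'}(B).$$
*Put $F=(\kappa^2_{v,t'})^{-1}\circ\kappa^1_{v,t}$. If $z\in B$ and $t_+(\xi^1_{v,t}(z))\le T$, then*
$$|D^iF(z)|\le C_{i,T}\,\delta^\vartheta\quad(i\ge1),\qquad t_+\big(\xi^2_{v,t'}(F(z))\big)\le\gamma^{-1}\log(1/\delta)+C_T .$$

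*Proof.* The point $w=\kappa^1_{v,t}(z)\in W$ is nontrapped, and $w+E=v+E$. Put $L=\ell_2(w)$, and define $t''$ by $\varphi_2^{t''}(w)=\xi^2_{v,t'}(F(z))$. Near $z$ we have $F=A_2\circ G\circ A_1$, where
$$A_1=(\kappa^2_{w,L})^{-1}\circ\kappa^1_{v,t},\qquad G=(\kappa^2_{w,t''})^{-1}\circ\kappa^2_{w,L},\qquad A_2=(\kappa^2_{v,t'})^{-1}\circ\kappa^2_{w,t''}.$$

The maps $S_1\circ\kappa^1_{v,t}$ and $S_2\circ\kappa^2_{w,L}$ are obtained from $\xi^1_{v,t}$ and $\xi^2_{w,L}$ by holonomies over times at most $T$. So they have bounded derivatives, and their differentials are bounded below. Since $S_1=S_2$, they parametrize the same germ of submanifold. Hence $A_1$ is tame, with constants depending on $T$.

Similarly, $\xi^2_{v,t'}$ and $\xi^2_{w,t''}$ parametrize the same germ, up to the holonomy between two sections through $\varphi_2^{t''}(w)$. Hence $A_2$ is tame.

By part 3 of Lemma 2.1, $|\det dF(z)|\asymp\delta$ and $|\det dG(0)|\asymp J_2(w,t'')/J_2(w,L)$. These two quantities are therefore comparable, with constants depending on $T$. Now (2.2) gives
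$$\Lambda^{-1}\log(1/\delta)-C_T\le L-t''\le\gamma^{-1}\log(1/\delta)+C_T .$$
The upper bound is the second claim. The lower bound and part 2 of Lemma 2.1 give $\|G\|_{C^i}\le C_{i,T}\delta^\vartheta$, and the first claim follows by the chain rule. ∎

The second lemma gives the gain from high regularity.

**Lemma 3.3.** *Let $0<\eta\le1$, let $z\in B$ satisfy $|z|\le\eta$, and let $g:B\to B$ satisfy $\|g\|_{C^k}\le C_k\eta$. Then every vector-valued $u\in C^k(B)$ satisfies*
$$\|u\circ g\|_{C^k}\le C_k'\Big(\max_{0\le i<k}|D^iu(z)|+\eta^k\|u\|_{C^k}\Big).$$
*If $u(0)=0$ and $g(0)=0$, the term $i=0$ can be omitted.*

*Proof.* Write $u=p+u_1$, where $p$ is the Taylor polynomial of degree $k-1$ at $z$. The polynomial contributes the first term.

On $g(B)$ we have $|D^iu_1|\le C\eta^{k-i}\|u\|_{C^k}$. In the chain rule, $D^iu_1$ is multiplied by $i$ derivatives of $g$, each of size $O(\eta)$. This gives the second term.

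For the last statement, apply the estimate to $u-u(z)$. Its composition with $g$ takes the value $-u(z)$ at $0$, so $|u(z)|$ obeys the same bound. ∎

### 3.3. Proof of Proposition 3.1

By symmetry it suffices to bound the derivatives of the germs themselves, up to a fixed order $r$. Let $\Lambda_r$ be a constant, depending only on $r$ and the two systems, which is large enough for (3.3) and (3.7) below. Fix $k>\Lambda_r/\gamma$. We then choose $s$ large, $\mu$ small and $\delta$ small, in this order.

**Step 1: matching the times.** Put $t_0'=1$, and choose $t_0\in[1,\ell_1(v)-1]$ with $J_2(v,1)=\delta J_1(v,t_0)$. If there is no such $t_0$, then $\ell_1(v)$ and $\ell_2(v)$ are bounded in terms of $\delta$ by (2.2) and (3.1), and there is nothing to prove. By (2.2),
$$\Lambda^{-1}\log(1/\delta)-C\le t_0\le\gamma^{-1}\log(1/\delta)+C .$$
For small $\delta$ we thus have $t_0\ge T_0$, and $\kappa^1_{v,t}(B)\subset W$ for all $t\ge t_0$.

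Put $t_m=t_0+ms$ for as long as $t_m\le\ell_1(v)-1$. By (3.1) and continuity, for small $\delta$ there is $t_m'\in[1,\ell_2(v)-1]$ with
$$J_2(v,t_m')=\delta J_1(v,t_m).$$
For large $s$, (2.2) gives
$$0\le t'_{m+1}-t'_m\le2\Lambda s/\gamma. \tag{3.2}$$

Write $\kappa^1_m,\xi^1_m$ for the maps of Lemma 2.1 in the first system at time $t_m$. Write $\kappa^2_m,\xi^2_m$ for those in the second system at time $t_m'$. Define
$$g_m=(\kappa^1_m)^{-1}\circ\kappa^1_{m+1},\qquad h_m=(\kappa^2_{m+1})^{-1}\circ\kappa^2_m .$$
For large $s$, the map $g_m$ sends $B$ to $B$ and satisfies $\|g_m\|_{C^k}\le C_ke^{-\gamma s}$. By (3.2), $h_m$ is defined on a ball whose radius depends only on $s$. It fixes $0$, its derivatives are bounded in terms of $s$, and
$$\|dh_m(0)\|\le e^{\Lambda_rs}. \tag{3.3}$$

Finally, Lemma 2.3 gives points $z_m\in B$ with
$$|z_m|\le e^{-\gamma s},\qquad t_+(\xi^1_m(z_m))\le T_s, \tag{3.4}$$
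where $T_s$ does not depend on $\delta$.

**Step 2: derivatives along the discs.** We show by induction that $F_m=(\kappa^2_m)^{-1}\circ\kappa^1_m$ is a well-defined map $B\to B$, and that
$$\|F_m\|_{C^k(B)}\le\mu. \tag{3.5}$$
For $m=0$ we have $\|F_0\|_{C^k}\le C_ke^{-\gamma t_0}\le C_k\delta^\vartheta$, which suffices for small $\delta$.

Assume (3.5) for some $m$. By (3.4) and Lemma 3.2, the derivatives of $F_m$ at $z_m$ of order $1,\dots,k$ are at most $C_{k,s}\delta^\vartheta$. Lemma 3.3 gives
$$\|F_m\circ g_m\|_{C^k}\le C_{k,s}\delta^\vartheta+C_ke^{-\gamma ks}\mu .$$
For our choice of parameters the right side is at most $\mu$. For small $\mu$, the map $F_{m+1}=h_m\circ F_m\circ g_m$ is therefore defined.

Split $h_m$ into its linear part and a remainder vanishing to second order at $0$. Using (3.3), we get
$$\|F_{m+1}\|_{C^k}\le C_{k,s}\delta^\vartheta+C_ke^{(\Lambda_r-\gamma k)s}\mu+C_{k,s}\mu^2 .$$
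The second term is at most $\mu/3$ for large $s$. The third is then at most $\mu/3$ for small $\mu$, and the first is at most $\mu/3$ for small $\delta$. This proves (3.5) for $m+1$.

**Step 3: transversal derivatives.** By Step 2, the map $H_m=P^{t'_m}_{2,v}\circ(P^{t_m}_{1,v})^{-1}$ is defined near every point of $\xi^1_m(B)$, and $H_m\circ\xi^1_m=\xi^2_m\circ F_m$. For $1\le i\le r$, put
$$U^i_m=(D^iH_m)\circ\xi^1_m .$$
We show by induction on $i$ that $\|U^i_m\|_{C^k(B)}$ is bounded uniformly in $m$ and $v$. The bounds may depend on $s$ and $\delta$. They hold for $m=0$, since $t_0$ is bounded in terms of $\delta$.

Let $p_m$ be the holonomy of the first flow from time $t_m$ to time $t_{m+1}$. Let $p_m'$ be that of the second flow from $t_m'$ to $t'_{m+1}$. Then $H_{m+1}=p_m'\circ H_m\circ p_m^{-1}$, and the chain rule gives
$$U^i_{m+1}=A^i_m\,(U^i_m\circ g_m)+b^i_m,\qquad A^i_mU=dp_m'\circ U\circ(dp_m^{-1})^{\otimes i}. \tag{3.6}$$
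Here $dp_m^{-1}$ is evaluated at $\xi^1_{m+1}$, and $dp'_m$ at $\xi^2_m\circ F_m\circ g_m$. The term $b^i_m$ is a polynomial in the $U^l_m\circ g_m$ with $l<i$, and in derivatives of $p_m'$ and $p_m^{-1}$ at these same points. It is bounded in $C^k$ by the induction hypothesis, and it vanishes for $i=1$.

We claim that
$$\|A^i_m\|_{C^k(B)}\le C_{k,r}\,e^{\Lambda_rs}. \tag{3.7}$$
By (3.2), we can split $p_m$ and $p'_m$ into $O(s)$ holonomies over times at most $1$. The differential of each piece is evaluated along a map $\xi^1_{v,t}\circ G$ or $\xi^2_{v,t'}\circ G\circ F_{m+1}$, with $G$ as in Lemma 2.1. By that lemma and (3.5), these maps are bounded in $C^k$ independently of $s$.

Thus $A^i_m$ is a product of $O((r+1)s)$ factors, each of sup norm at most $C$ and of $C^k$ norm at most $C_k$. A derivative of order at most $k$ hits at most $k$ of them. So the Leibniz rule gives the bound $C_{k,r}s^kC^{O((r+1)s)}$, which is (3.7) with $\Lambda_r$ independent of $k$.

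Since $S_1=S_2$, the germ of $H_m$ at $\xi^1_m(z_m)$ can also be computed by following the first flow to the exit, and then following the second flow backwards. By (3.4) and Lemma 3.2, both times are bounded in terms of $s$ and $\delta$. Hence all derivatives of $U^i_m$ at $z_m$ are bounded.

Now (3.6), (3.7) and Lemma 3.3 give
$$\|U^i_{m+1}\|_{C^k}\le C_{k,r}e^{(\Lambda_r-\gamma k)s}\|U^i_m\|_{C^k}+C_{k,r,s,\delta}.$$
For large $s$ the coefficient is at most $1/2$, which closes the induction.

**Step 4: conclusion.** Evaluating $U^i_m$ at $0$, we bound the derivatives of $H_m$ up to order $r$ at $\varphi_1^{t_m}(v)$. Let $t,t'$ be as in the proposition. Some $t_m$ is within a bounded distance of $t$, and then $|t'-t'_m|$ is bounded by (2.2). The germ in the proposition is therefore $H_m$ composed with two holonomies over bounded times. ∎

## 4. Construction of the conjugacy

### 4.1. A smooth map preserving trajectories

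We still assume only scattering equivalence. For $x\in\mathcal U_1\setminus K_1$, define a trajectory $\mathcal O(x)$ of $X_2$ in $\mathcal U_2$, and for $y\in\mathcal O(x)$ a germ $H_{x,y}:\Sigma_x\to\Sigma_y$, as follows.

- If $x\notin\Gamma_+$, then $\mathcal O(x)$ has the same entry point as $x$, and $H_{x,y}=(\beta_-|_{\Sigma_y})^{-1}\circ\beta_-|_{\Sigma_x}$.
- If $x\notin\Gamma_-$, then $\mathcal O(x)$ has the same exit point as $x$, and $H_{x,y}=(\beta_+|_{\Sigma_y})^{-1}\circ\beta_+|_{\Sigma_x}$.

The two definitions agree at nontrapped points. Using Hilbert–Schmidt norms, put
$$q(x,y)=\|dH_{x,y}(x)\|^2+\|dH_{x,y}(x)^{-1}\|^2 .$$

**Lemma 4.1.** *There are $R_0,C$ and a neighborhood $V$ of $K_1$ such that for $x\in V\setminus K_1$ the set*
$$I(x)=\{y\in\mathcal O(x): q(x,y)<R_0+2\}$$
*has the following properties.*

1. *It contains a piece of trajectory of duration $1$ on which $q\le R_0$.*
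2. *It is contained in a piece of trajectory of duration $C$, and every $y\in I(x)$ satisfies $t_\pm(y)\ge C+2$.*
3. *The germs $H_{x,y}$ with $y\in I(x)$ form a tame family.*

*Proof.* Cover $\Gamma_-\cap\partial\mathcal U$ by finitely many sets $W'$ as in §3.1. First let $x=\varphi_1^t(v)$ be nontrapped and close to $K_1$. Then $t$ and $\ell_1(v)-t$ are large, and $v$ lies in one of the sets $W'$.

By (2.2) and (3.1), there is $t'$, far from $0$ and from $\ell_2(v)$, with $J_2(v,t')=J_1(v,t)$. Proposition 3.1 gives property 1 for some $R_0$.

Conversely, let $y=\varphi_2^{t'}(v)\in I(x)$. The ratio $J_2(v,t')/J_1(v,t)$ is the determinant of $dH_{x,y}$ on a subspace, so it is bounded above and below. Proposition 3.1 gives property 3. By (2.2) and (3.1), $t'$ is determined up to a bounded error, and
$$C^{-1}t_\pm(x)-C\le t_\pm(y)\le Ct_\pm(x)+C. \tag{4.1}$$
Together with (2.1), this gives property 2 when $V$ is small.

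Now let $x\in\Gamma_-\setminus K_1$, and approximate it by nontrapped points $x_i$. The times $t_-(x_i)$ are bounded, so $t_-$ is uniformly bounded on $I(x_i)$ by (4.1). For $x\notin\Gamma_+$, all derivatives of $H_{x,y}$ depend continuously on $x$ and $t_-(y)$. The three properties therefore pass to the limit. The case $x\in\Gamma_+\setminus K_1$ is the same, with $t_+$ in place of $t_-$. ∎

**Proposition 4.2.** *There is a smooth map $\psi:V\to\mathcal U_2$ such that $\psi(x)\in\mathcal O(x)$ for all $x\in V\setminus K_1$.*

*Proof.* Take a smooth $\chi\ge0$ which equals $1$ on $[0,R_0]$ and vanishes on $[R_0+1,\infty)$. For $x\in V\setminus K_1$, parametrize $\mathcal O(x)$ by time, and let $\psi(x)$ be the center of mass of the density $\chi(q(x,\cdot))$. By Lemma 4.1 this density has compact support and total mass at least $1$.

Fix $x$ and $y\in I(x)$. Let $\widetilde H$ be the local projection onto $\Sigma_x$ along the flow, followed by $H_{x,y}$. Its derivatives at $x$ are uniformly bounded, and $\widetilde H(x')\in I(x')$ for $x'$ near $x$. Put
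$$\tilde q(x',\sigma)=q\big(x',\varphi_2^\sigma(\widetilde H(x'))\big),\qquad|\sigma|\le C+1 .$$
This function is computed from the map which $d(\varphi_2^\sigma\circ\widetilde H)(x')$ induces between the spaces normal to the two flows, and from the inverse of that map. So it is smooth, with uniformly bounded derivatives at $x'=x$.

By property 2 of Lemma 4.1,
$$\psi(x')=\varphi_2^{\bar\sigma(x')}(\widetilde H(x')),\qquad \bar\sigma(x')=\frac{\int_{-C-1}^{C+1}\sigma\,\chi(\tilde q(x',\sigma))\,d\sigma}{\int_{-C-1}^{C+1}\chi(\tilde q(x',\sigma))\,d\sigma}.$$
Thus $\psi$ is smooth on $V\setminus K_1$, has bounded derivatives of every order, and takes values in a compact subset of $\mathcal U_2$. Embed $\mathcal M_2$ in a Euclidean space and apply Lemma 2.4. ∎

Define two smooth functions which measure the time shift of $\psi$:
$$u_-=t_-\circ\psi-t_-\ \text{ on }V\setminus\Gamma_+,\qquad u_+=t_+-t_+\circ\psi\ \text{ on }V\setminus\Gamma_- .$$
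At nontrapped points,
$$u_--u_+=c,\qquad\text{where } c:=(\ell_2-\ell_1)\circ\beta_- . \tag{4.2}$$

### 4.2. Proof of Theorem 1

Assume that $\ell_1=\ell_2$. Define $\Psi$ on $\overline{\mathcal U}_1\setminus K_1$ by
$$\Psi(x)=\varphi_2^{t_-(x)}(\beta_-(x))\ \text{ for }x\notin\Gamma_+,\qquad \Psi(x)=\varphi_2^{-t_+(x)}(\beta_+(x))\ \text{ for }x\notin\Gamma_- .$$
The two formulas agree at nontrapped points. They give a homeomorphism onto $\overline{\mathcal U}_2\setminus K_2$ which is the identity on the boundary, is smooth in the interior, and conjugates the flows.

By (4.2), $u_-$ and $u_+$ glue to a function $u\in C^\infty(V\setminus K_1)$, and
$$\Psi(x)=\varphi_2^{-u(x)}(\psi(x)). \tag{4.3}$$
Since $\psi$ is smooth on $V$ and preserves trajectories on a dense set, $d\psi(X_1)=a\,X_2\circ\psi$ for some $a\in C^\infty(V)$. Then $X_1u=a-1$, and Lemma 2.5 shows that $u$ extends smoothly across $K_1$. By (4.3), so does $\Psi$.

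The same argument applies to $\Psi^{-1}$. By density, the two extensions are inverse to each other and conjugate the flows. ∎

## 5. Geodesic flows

Let $\overline{\mathcal U}_j=SM_j$, let $\pi_j:SM_j\to M_j$ be the projection, and let $\alpha_j$ be the Liouville $1$-form. The pullbacks of $\alpha_1$ and $\alpha_2$ to the boundary are the same form $\alpha_\partial$.

### 5.1. Recovering the lengths

We prove part 1 of Theorem 2. Since $\alpha_j$ is invariant and $\alpha_j(X_j)=1$, we have in the interior
$$\alpha_j=\beta_-^*\alpha_\partial+dt_-\ \text{ off }\Gamma_+,\qquad \alpha_j=\beta_+^*\alpha_\partial-dt_+\ \text{ off }\Gamma_- . \tag{5.1}$$
This gives the first variation formula $d\ell_j=S^*\alpha_\partial-\alpha_\partial$. So the function $c$ in (4.2) is locally constant on the nontrapped set. It tends to $0$ at $\partial_0\mathcal U_1$, and therefore vanishes near $\partial_0\mathcal U_1$.

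By (5.1), we also have
$$\psi^*\alpha_2-\alpha_1=du_\mp\quad\text{on }V\setminus\Gamma_\pm. \tag{5.2}$$
The left side is smooth on all of $V$ by Proposition 4.2. We use it to express $c$ as the integral of a closed form.

Let $Z$ be the closure of $\{c\ne0\}$. It misses $\partial_0\mathcal U_1$, so the sets
$$Z_\pm=\big(\Gamma_\pm\cup(Z\cap\partial_\pm\mathcal U_1)\big)\setminus K_1$$
are disjoint and closed in $\overline{\mathcal U}_1\setminus K_1$. Choose a smooth function $\theta$ on $\overline{\mathcal U}_1\setminus K_1$, equal to $0$ near $Z_-$ and to $1$ near $Z_+$. Choose also $\chi_0\in C_0^\infty(V)$ equal to $1$ near $K_1$. The functions
$$w_-=\chi_0u_-+(1-\chi_0)\theta c,\qquad w_+=\chi_0u_++(1-\chi_0)(\theta-1)c$$
extend smoothly to $\overline{\mathcal U}_1\setminus\Gamma_+$ and $\overline{\mathcal U}_1\setminus\Gamma_-$ respectively. On the overlap, $w_--w_+=c$.

Hence $dw_-$ and $dw_+$ glue to a closed form $\omega$ on $\overline{\mathcal U}_1\setminus K_1$. By (5.2), $\omega$ extends smoothly across $K_1$. Near the boundary $\omega=c\,d\theta$, which vanishes there by the choice of $\theta$.

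Let $x(t)$, $0\le t\le\ell_1(v)$, be the geodesic with nontrapped entry vector $v$. Integrating $dw_-$ along its lift gives
$$\int_{(x,\dot x)}\omega=c(v). \tag{5.3}$$
Reversing a geodesic does not change its length in either manifold, so $c(-S(v))=c(v)$. The lift of the reversed geodesic is the curve $(x,-\dot x)$ run backwards. So (5.3), applied to $-S(v)$, gives
$$\int_{(x,-\dot x)}\omega=-c(v).$$

Let $e(t)$ be a parallel unit normal field along $x$. The curves $(x,\cos\sigma\,\dot x+\sin\sigma\,e)$, $0\le\sigma\le\pi$, deform $(x,\dot x)$ into $(x,-\dot x)$. Their endpoints stay in $\partial SM_1$, where $\omega=0$. By Stokes' theorem the two integrals are equal. Thus $c=0$, and Theorem 1 applies. ∎

### 5.2. Recovering the marking

We prove part 2 of Theorem 2. A connected manifold with nonempty boundary has a unit vector field $Y:M_1\to SM_1$. Put
$$f=\pi_2\circ\Psi\circ Y .$$
Then $f$ is the identity on the boundary. Since $n\ge3$, the maps $\pi_1$ and $\pi_2$, and hence $Y$ and $f$, induce isomorphisms of fundamental groups.

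The curves $Y\circ x_{1,v}$ and $(x_{1,v},\dot x_{1,v})$ are two lifts of the same path to a sphere bundle, so they are homotopic through lifts. The map $\pi_2\circ\Psi$ is constant on each fiber over $\partial M_1$. Applying it gives a homotopy from $f\circ x_{1,v}$ to $x_{2,v}$ with fixed endpoints.

The lift of $f$ therefore identifies $\partial\widetilde M_1$ with $\partial\widetilde M_2$ equivariantly. Under this identification, the geodesics between two given boundary points correspond bijectively and have the same lengths. By strict convexity, the distance between two boundary points is the least of these lengths. ∎

### 5.3. Proof of Theorem 3

Let $\mathbb X$ be the symmetric space on which $M_1$ is modelled, and let $\Pi$ be the common fundamental group. The developing map identifies $\widetilde M_1$ with a closed convex subset of $\mathbb X$, so that $M_1\subset N:=\Pi\backslash\mathbb X$.

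Let $b_\zeta$, $\zeta\in\partial\mathbb X$, be the Busemann functions vanishing at a fixed origin, and let $d\zeta$ be the visual measure at that origin. Let $h$ be the constant trace of $\nabla^2b_\zeta$. The visual measure at $x$ is then $e^{-hb_\zeta(x)}d\zeta$.

We use two facts from [BCG]. Let $\mathsf m$ be a probability measure equivalent to $d\zeta$. First, the function $\int b_\zeta\,d\mathsf m$ has a unique critical point, called the *barycenter* of $\mathsf m$. Second, at every point of $\mathbb X$ the positive definite forms
$$Q=\int db_\zeta\otimes db_\zeta\,d\mathsf m,\qquad L=\int\nabla^2b_\zeta\,d\mathsf m$$
satisfy, for $n\ge3$,
$$(\det Q)^{1/2}\le(\sqrt n/h)^n\det L,\qquad\text{with equality only if }Q=I/n. \tag{5.4}$$
See [BCG, Appendix B], and Ruan [Ru] for the Cayley plane.

By Theorem 2, the restriction of $b_\zeta$ to $\partial\widetilde M_1=\partial\widetilde M_2$ is $1$-Lipschitz for the distance of $\widetilde M_2$. Hence
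$$\tilde b_\zeta(y)=\inf_{p\in\partial\widetilde M_2}\big(b_\zeta(p)+\operatorname{dist}(p,y)\big)$$
is a $1$-Lipschitz extension of it to $\widetilde M_2$. This extension transforms under $\Pi$ in the same way as $b_\zeta$.

Let $\mathsf m_y$ be the probability measure proportional to $e^{-h\tilde b_\zeta(y)}d\zeta$, and let $\Phi(y)$ be its barycenter. The map $\Phi$ is equivariant, and it is locally Lipschitz by the implicit function theorem. It is the identity on the boundary, because the visual measure at $x$ has barycenter $x$. It descends to a map $\Phi:M_2\to N$.

For almost every $y$, the function $\tilde b_\zeta$ is differentiable at $y$ for almost every $\zeta$. Differentiating the equation $\int db_\zeta|_{\Phi(y)}\,e^{-h\tilde b_\zeta(y)}d\zeta=0$ and using the Cauchy–Schwarz inequality, we get
$$|L(d\Phi(a),e)|\le h\,Q(e,e)^{1/2}\,Q'(a,a)^{1/2},\qquad Q'=\int d\tilde b_\zeta\otimes d\tilde b_\zeta\,d\mathsf m_y. \tag{5.5}$$
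Here $Q$ and $L$ are taken at $\Phi(y)$ with $\mathsf m=\mathsf m_y$. Since $\operatorname{tr}Q'\le1$, we have $\det Q'\le n^{-n}$. So (5.4) and (5.5) give
$$|\det d\Phi|\le\frac{h^n(\det Q\,\det Q')^{1/2}}{\det L}\le1. \tag{5.6}$$

The composition of $\Phi$ with the nearest point retraction $N\to M_1$ is the identity on the boundary. It thus has degree $1$ modulo $2$ and is onto. It follows that $\Phi(M_2)$ contains the interior of $M_1$, and
$$\operatorname{vol}M_1\le\int_{M_2}|\det d\Phi|\le\operatorname{vol}M_2 .$$
The two volumes are equal by Santaló's formula, because $\ell_1=\ell_2$ and $\Gamma_\pm$ have measure zero.

Hence equality holds in (5.6) almost everywhere. This forces $Q=Q'=I/n$ and $\det L=(h/n)^n$. Since $\operatorname{tr}L=h$, we get $L=(h/n)I$. Then (5.5) gives $\|d\Phi\|\le1$ almost everywhere, so $\Phi$ is $1$-Lipschitz.

Lift $x_{2,v}$ to $\widetilde M_2$. Its image under $\Phi$ is a $1$-Lipschitz curve in $\mathbb X$ which joins the endpoints of the lifted $x_{1,v}$ in time $\ell_1(v)$. That time is the distance between these endpoints, so the curve is the lifted $x_{1,v}$. By density,
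$$\Phi\circ\pi_2=\pi_1\circ\Psi^{-1}\quad\text{on }SM_2 .$$

Thus $\Phi$ maps $M_2$ onto $M_1$ and is smooth in the interior. Differentiating along geodesics shows that $d\Phi=\Psi^{-1}$ on unit vectors. So $\Phi$ is a local isometry in the interior, and it is injective because $\Psi^{-1}$ is. It fixes the boundary, so it is the identity in boundary normal coordinates and is smooth up to the boundary. Its inverse is the required isometry. ∎

## 6. Examples

### 6.1. Convex co-compact manifolds

Let $N$ be a noncompact convex co-compact hyperbolic manifold of dimension at least three. Let $M_1$ be a compact neighborhood of its convex core with smooth strictly convex boundary. By Theorem 3, $M_1$ is determined by its scattering map among all smooth strictly convex manifolds with hyperbolic trapped set.

This includes three-manifolds whose convex core has positive volume and totally geodesic boundary, an example discussed in [CGL, §1.3]. There the layer stripping method of [SUV] does not enter the core.

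### 6.2. The role of the assumptions

On the solid torus $\{x_1^2+x_2^2\le1\}\times\mathbb S^1$, consider
$$X=-a(x_1\partial_{x_1}+x_2\partial_{x_2})+\partial_{x_3},\qquad a>0 .$$
These fields satisfy (A1)–(A3), and their scattering maps have empty domain. Different values of $a$ give flows which are not smoothly conjugate. So Theorem 1 fails without (A4).

Without hyperbolicity, there are non-isometric surfaces with the same lens data [CH]. There are also surfaces with the same scattering map but different travel times [CW].
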